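\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Pois}{\mathcal{S}}
\newcommand{\te}{\tilde{e}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\cok}{cok}
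\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Does the $p$-adic Anderson model have random matrix statistics?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model over the $p$-adic integers: the adjacency matrix of a box in $\Z^d$, plus an independent random potential on the diagonal. For odd $p$, every $d\ge 2$ and any nondegenerate potential, including a Bernoulli one, we show that its cokernel and its eigenvalues have the same limit laws as those of a Haar-distributed symmetric matrix, and that its eigenvectors over $\Z_p$ are completely delocalized. We also show that for a wide wire with dilute strong impurities, the singular numbers of the transfer matrix converge to Van Peski's $p$-adic Dyson Brownian motion. The main input is an estimate showing that the transfer dynamics forgets its boundary condition after a number of rows which is polylogarithmic in the width.
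\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface} Random matrix theory makes three predictions about a disordered metal:
\begin{enumerate}[label=(\Roman*)]
\item its energy levels have the local statistics of an invariant matrix ensemble,\label{i:stat}
\item its eigenvectors are spread over the whole sample, and\label{i:deloc}
\item the singular values of its transfer matrix follow a multiplicative Dyson Brownian motion as the sample is made longer.\label{i:dbm}
\end{enumerate}
These predictions are remarkable because the Hamiltonian of the metal has none of the symmetry of the models which describe it. It couples only neighboring sites of a lattice, and only its diagonal need be random.

The invariant models all have $p$-adic counterparts. In particular, Van Peski \cite{VP} identified the $p$-adic Dyson Brownian motion by classifying the singular numbers of isotropic processes on $\GL_N(\Q_p)$, and found a reflected Poisson walk. This leaves the question of whether these objects, like the classical ones, govern systems on a lattice. We show that they do, by proving $p$-adic versions of \ref{i:stat}, \ref{i:deloc} and \ref{i:dbm} for the nearest-neighbor Anderson model. The main results are Theorems \ref{thm:cok} and \ref{thm:eig}, which give \ref{i:stat} in every dimension $d\geq 2$.

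\subsection{The Anderson model} Let $\La$ be a finite graph with adjacency matrix $A_\La$. The model of Anderson \cite{And} is the symmetric matrix
\begin{equation}\label{eq:H}
H=A_\La+\diag(V_z)_{z\in\La},
\end{equation}
where the \emph{potential} $(V_z)_{z\in \La}$ has independent entries. When $\La$ is a large box in $\Z^d$ and the potential is real, \ref{i:stat} and \ref{i:deloc} are predicted for $d\ge3$ at weak disorder in the bulk of the spectrum, while localization is predicted for $d=2$.

The eigenvalue equation for $H$ can be solved one row of $\La$ at a time, and this expresses it as a product of symplectic \emph{transfer matrices}. The theory of Dorokhov and Mello-Pereyra-Kumar (DMPK) replaces these sparse factors by isotropic ones, which yields \ref{i:dbm}. We refer to Beenakker \cite{Bee} for a survey.

\subsection{$p$-adic random matrix theory} Any $g\in\GL_n(\Q_p)$ lies in the double coset of a unique matrix $\diag(p^{\nu_1},\ldots,p^{\nu_n})$ with $\nu_1\ge\dots\ge\nu_n$ under $\GL_n(\Z_p)$. The $\nu_i$ are its \emph{singular numbers}. If $g$ has entries in $\Z_p$, they record the isomorphism type of $\cok(g)=\Z_p^n/g\Z_p^n$. For an $n\times n$ symmetric matrix over $\Z_p$ with the additive Haar distribution, the analogue of the Gaussian orthogonal ensemble, Clancy-Kaplan-Leake-Payne-Wood \cite{CKLPW} showed that the law of the cokernel converges as $n\to\infty$ to
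\begin{equation}\label{eq:sym}
\mu_{\mathrm{sym}}(G):=\frac{\#\{\text{symmetric perfect pairings }G\times G\to\Q/\Z\}}{|G|\,|\Aut G|}\prod_{i\ge0}(1-p^{-2i-1}),
\end{equation}
where $G$ runs over finite abelian $p$-groups.

Wood \cite{Wood} proved that \eqref{eq:sym} is universal for symmetric matrices with independent entries and for sandpile groups of Erd\H{o}s-R\'enyi graphs; see also Nguyen-Wood \cite{NW}. Much later work, for this law and for its nonsymmetric counterpart the Cohen-Lenstra law, asks how little randomness is enough. M\'esz\'aros \cite{Mreg} treated random regular graphs, and Jung-Lee-Yu \cite{JLY} treated sparse matrices with independent entries. These are mean-field models, in which any two indices may interact.

The closest results to ours concern band matrices. M\'esz\'aros \cite{Mband} showed that a Haar band matrix of size $n$ has Cohen-Lenstra statistics exactly when its band width exceeds $\log_pn$ by a diverging amount, and interpreted this as a localization transition. Rajagopal \cite{Raj} allowed general entries at band width $(\log n)^{1+\delta}$, and Kang-Lee-Yu \cite{KLY} studied other patterns of zeros. In these results the number of random entries per row must diverge. We know of no earlier universality theorem for cokernels of matrices supported on a fixed lattice.

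Eigenvalues of Haar $p$-adic matrices were studied by Shen-Van Peski \cite{SVP}, and their universality for independent entries was shown by Shen \cite{Shen}. They are encoded by the cokernel of $x-H$ over $\Z_p[x]$, an object used by Cheong-Yu \cite{CY} and, for symmetric matrices, by Lvov-Van Werde \cite{LVW}. Finally, universality results related to the reflected Poisson walks of \cite{VP} are known for products of invariant matrices \cite{VPsea} and of matrices with iid entries \cite{NVP,Lvov}.

\subsection{Universality on boxes}

\begin{defi}
A \emph{box} with sides $L_1\ge\dots\ge L_d$ is a Cartesian product of $d$ graphs with $L_1,\ldots,L_d$ vertices, each of which is a path or a cycle. A potential is \emph{$\eps$-balanced} (at $p$) if its entries are independent and $\Pr(V_z\equiv b \bmod p)\le1-\eps$ for all $z$ and $b$.
\end{defi}

Thus the boundary condition in each direction may be Dirichlet or periodic. The $V_z$ need not be identically distributed, so everything below holds equally with the graph Laplacian in place of $A_\La$. For the next three theorems, fix an odd prime $p$, a dimension $d\ge2$ and $\eps>0$. Let $\La_n$ be boxes whose second longest side $L_2$ tends to infinity, and let $H_n$ be the matrix \eqref{eq:H} on $\La_n$ with an $\eps$-balanced $\Z_p$-valued potential.

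\begin{thm}\label{thm:cok}
For every finite abelian $p$-group $G$,
\[
\lim_{n\to\infty}\Pr(\cok(H_n)\cong G)=\mu_{\mathrm{sym}}(G).
\]
\end{thm}

No relation between the side lengths is required. The hypothesis $L_2\to\infty$ is necessary, since $\cok(H_n)$ is generated by $2L_2\cdots L_d$ elements. For an example, join each vertex of the $L\times L$ grid to a sink independently with probability $1/2$. Theorem \ref{thm:cok} says that the Sylow $p$-subgroup of the sandpile group of this graph has the same limit law as that of an Erd\H{o}s-R\'enyi graph.

We turn to eigenvalues, for which no rescaling is needed. For a monic $f\in\Z_p[x]$ and a matrix $H$ over $\Z_p$, let $P_f(H)\in\Z_p[x]$ be the monic polynomial whose roots, with multiplicity, are the eigenvalues $\la\in\overline{\Q}_p$ of $H$ with $|f(\la)|_p<1$. Taking $f=x^q-x$ captures all eigenvalues in all finite extensions of $\Q_p$ with residue field $\F_q$.

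\begin{thm}\label{thm:eig}
For every monic $f\in\Z_p[x]$ and every $k\geq 1$, the polynomial $P_f(H_n)\bmod p^k$ converges in distribution. Its limit is the same as for Haar-distributed symmetric matrices over $\Z_p$ of size tending to infinity.
\end{thm}

The third result says that the entries of every eigenvector over $\Z_p$, normalized to have norm $1$, are equidistributed in $\Z_p$. It applies to approximate eigenvectors as well.

\begin{thm}\label{thm:deloc}
Fix $k\ge1$ and $\delta>0$. With probability tending to $1$, every $\psi\in\Z_p^{\La_n}\setminus p\Z_p^{\La_n}$ with $H_n\psi\equiv \la\psi\bmod p^k$ for some $\la\in\Z_p$ satisfies
\[
\left|\frac{\#\{z\in\La_n:\psi(z)\equiv b \bmod p^k\}}{|\La_n|}-p^{-k}\right|\le\delta\qquad\text{for all }b\in\Z/p^k\Z.
\]
\end{thm}

In contrast with the real predictions, there is no condition on the strength of the disorder, and the plane behaves like higher dimensions.

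\subsection{$p$-adic Dyson Brownian motion in a wire} Let $\Gamma$ be a connected graph on $N$ vertices. On the wire $\Gamma\times\Z_{\ge1}$, write $\psi_s$ for the restriction of $\psi$ to the \emph{row} $\Gamma\times\{s\}$, and $V_s$ for the diagonal matrix of the potential on that row. The equation $H\psi=x\psi$ on row $s$ reads $(\psi_s,\psi_{s+1})=g_s(\psi_{s-1},\psi_s)$, where
\begin{equation}\label{eq:transfer}
g_s(u,v):=\big(v,\,-u-(A_\Gamma+V_s-x)v\big).
\end{equation}
Take $x=0$. If the potential lies in $\Z_p$ then $g_s\in\Sp_{2N}(\Z_p)$, and the singular numbers do not move. We therefore add impurities of the smallest size which moves them: independently with probability $\eta$ for each row, $p^{-1}$ is added to the potential at a uniformly chosen site of that row. The singular numbers of the symplectic matrix $g_s\cdots g_1$ have the form $(\la_1,\ldots,\la_N,-\la_N,\ldots,-\la_1)$, and we set $\la(s):=(\la_1,\ldots,\la_N,0,0,\ldots)$.

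\begin{defi}[{\cite{VP}}]\label{def:dbm}
The \emph{$p$-adic Dyson Brownian motion} with infinitely many particles is the process $\Pois^{(\infty)}(\tau)$, $\tau\geq 0$, on integer partitions which starts at $(0,0,\ldots)$ and evolves as follows. Independently for each $j\ge1$, at rate $p^{-j}$, the $j$th part is increased by $1$ and the parts are then sorted into decreasing order.
\end{defi}

The sorting is the reflection at the walls of the Weyl chamber described in \cite{VP}.

\begin{thm}\label{thm:dbm}
Let $p$ be odd and $\eps>0$. Consider a sequence of wires whose cross-sections $\Gamma$ are connected, have uniformly bounded degrees and have $N\to\infty$ vertices. Suppose that the potential before impurities are added is $\Z_p$-valued and $\eps$-balanced, and that $0<\eta=o\big(N^{-1}(\log N)^{-10}\big)$. Then
\[
\la(\lfloor\tau/\eta\rfloor)\longrightarrow\Pois^{(\infty)}((p-1)\tau)\qquad\text{in finite-dimensional distributions.}
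\]
\end{thm}

So the isotropy assumed in \cite{VP}, and in DMPK theory, is here produced by the lattice.

\subsection{The general result} Theorems \ref{thm:cok} and \ref{thm:eig} come from one statement about modules, which allows any cross-section of bounded degree and any finite set of odd primes.

\begin{thm}\label{thm:main}
Fix an odd integer $a\geq 3$, a finite quotient ring $R$ of $(\Z/a\Z)[x]$, and constants $\eps,\Delta>0$. Let $\La_n$ be the product of a connected graph, with $N_n\to\infty$ vertices and degrees at most $\Delta$, and a path or cycle with $m_n\ge(\log N_n)^{22}$ vertices. Let $H_n$ be the matrix \eqref{eq:H} on $\La_n$, with a $\Z/a\Z$-valued potential which is $\eps$-balanced at each prime dividing $a$. Then the $R$-module
\[
\cok_R(H_n-x):=R^{\La_n}/(H_n-x)R^{\La_n}
\]
converges in distribution. The limit is the unique law of a random finite $R$-module $X$ with
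\begin{equation}\label{eq:moments}
\E\,\#\Sur_R(X,M)=|{\wedge^2_R}M|\qquad\text{for every finite $R$-module }M.
\end{equation}
The same limit is obtained from uniformly random symmetric matrices over $\Z/a\Z$ of size tending to infinity.
\end{thm}

Let us describe the proof. By Wood's moment method, it is enough to count in expectation the solutions $\psi\in M^\La$ of $H\psi=x\psi$. The transfer matrices turn this into a question about a Markov chain on $M^{2N}$. A spectral gap alone is of no use on a cube: the boundary condition has exponentially large norm in $N=L^{d-1}$, while the chain runs for only $L$ steps. We instead show that the invariant functions of the chain are spanned by boundedly many product vectors, which we call \emph{phases}. Cutting the cross-section into small blocks, we count the \emph{defects}, the places where neighboring blocks are not in a common phase. Functions with more than $k$ defects decay at a rate proportional to $k$. On the other hand, the solution space is Lagrangian, and this forces its component with at most $k$ defects to have norm $N^{O(k)}$. Together these facts give relaxation in polylogarithmic time.

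\begin{rmk}
Several ingredients have relatives elsewhere. Over $\mathbb{R}$, Gol'dsheid-Margulis \cite{GM} showed that the transfer matrices of a strip generate a Zariski dense subgroup of the symplectic group; Lemma \ref{lem:generate} is a local version over finite rings. Transfer matrices modulo primes were used for $d=1$ by Bary-Soroker-Hokken-Sodin \cite{BHS}. Our phases resemble the commutant of the Clifford group found by Gross-Nezami-Walter \cite{GNW}. Nearly orthogonal product vectors and the domain walls between them are standard tools for random quantum circuits, see \cite{BHH,DHB}. The final iteration follows the pattern of Nash inequalities for Markov chains \cite{DSC}.
\end{rmk}

\begin{rmk}
We have not optimized the exponent $22$, but it cannot be taken below $1$. Suppose the cross-section has order $N$ disjoint pairs of leaves, each pair with a common neighbor, and the potential is uniform modulo $p$. The two columns above a pair support an antisymmetric kernel vector modulo $p$ with probability at least $p^{-2m}$, independently for each pair. Hence the corank diverges if $m=o(\log N)$.
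\end{rmk}

\subsection{What about $p=2$?} Theorem \ref{thm:cok} is false for $p=2$. On a torus all degrees are even, so $\psi^TH\psi=\sum_z(H\psi)(z)$ for every $\psi\in\F_2^\La$. It follows that changing one $V_z$ modulo $2$ always changes the corank by one. Indeed, if the basis vector $\delta_z$ is not in the image of $H$ then the corank drops, and if $\delta_z=H\psi$ then $\psi(z)=1$ and $\psi$ joins the kernel. For a uniform potential the corank is therefore even with probability exactly $1/2$. This fails for the limiting corank law of symmetric matrices, whose weights are proportional to $\prod_{i=1}^r(2^i-1)^{-1}$. We have not determined the limit at $p=2$ on tori or on Dirichlet boxes, where the boundary removes this obstruction. We also do not treat infinitely many primes at once, or domains which are not cylinders.

\subsection{Notation} We fix $a,R,\eps,\Delta$ as in Theorem \ref{thm:main}, and a nonzero finite $R$-module $M$. Exterior and tensor products of modules are over $R$ unless marked otherwise. In Sections \ref{sec:prelim} and \ref{sec:relax}, positive constants $c,C$ and implied constants depend only on these data, and may change from line to line. Spaces $\ell^2$ use counting measure. We write $\|\cdot\|$ for the norm of a vector or the Hilbert-Schmidt norm of an operator, and $\|\cdot\|_{op}$ for the operator norm.

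\subsection{Outline} Section \ref{sec:prelim} collects the symplectic algebra we need. Section \ref{sec:relax} proves the relaxation estimate. In Section \ref{sec:moments} we deduce Theorem \ref{thm:main} and Theorems \ref{thm:cok}--\ref{thm:deloc}, and in Section \ref{sec:dbm} we prove Theorem \ref{thm:dbm}.

\section{Symplectic preliminaries}\label{sec:prelim}

For a finite set of sites $W$, let $R^{2W}$ be the free module with basis $e_i,f_i$ for $i\in W$. We write $(u,v)=\sum_i (u_ie_i+v_if_i)$ and
\[
\omega\big((u,v),(u',v')\big)=u\cdot v'-v\cdot u'.
\]
Let $\Sp_W$ be the group of automorphisms preserving $\omega$. If $W\subset W'$, we regard $\Sp_W$ as a subgroup of $\Sp_{W'}$. For $b\in R$ and vectors $y,y'$ with $\omega(y,y')=0$, define elements of $\Sp_W$ by
\[
t_y(b):\xi\mapsto\xi+b\,\omega(y,\xi)y,\qquad t_{y,y'}:\xi\mapsto\xi+\omega(y,\xi)y'+\omega(y',\xi)y.
\]
Their orders divide $a$, and so are odd. Conjugating them by $g\in\Sp_W$ replaces $y,y'$ by $gy,gy'$. We call $t_y(b)$ and $t_{by,y'}$ \emph{elementary} when $y$ is a basis vector and $y'$ is a basis vector at a different site.

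The ring $R$ is a product of local rings, and modules, submodules, exterior squares and symplectic groups all split accordingly. We use this several times to reduce to the case of local $R$. The first lemma is standard Gaussian elimination.

\begin{lemma}\label{lem:gauss}
Every $g\in\Sp_W$ is a product of at most $C|W|^2$ elementary matrices.
\end{lemma}

\begin{proof}
Assume $R$ is local and fix $i\in W$. Some coordinate of $ge_i$ is a unit, so two elementary matrices suffice to make its $e_i$-coordinate $1$. A further $O(|W|)$, of the form $t_{bf_i,y'}$ and $t_{f_i}(b)$, clear the other coordinates. Now $ge_i=e_i$, so $gf_i$ has $f_i$-coordinate $1$. Its other coordinates are cleared by $O(|W|)$ matrices $t_{be_i,y'}$ and $t_{e_i}(b)$, which fix $e_i$. The result lies in $\Sp_{W\setminus\{i\}}$, and we induct.
\end{proof}

The next lemma is where we need $a$ to be odd.

\begin{lemma}\label{lem:generate}
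Let $i\ne j$ be sites, let $z\in R^{2W}$ vanish at $i$ and $j$, and let $\te=f_i+xe_i-e_j+z$. The group $\cG$ generated by $t_y(1)$ for $y\in\{\te,e_i,f_i,e_j,f_j\}$ contains $\Sp_{\{i,j\}}$.
\end{lemma}

\begin{proof}
The group $\cG$ contains the image of $\SL_2(\Z)$ acting at $i$ and at $j$, and in particular the sign change at either site. Put $y_0=f_i+xe_i$. Since $y_0,e_j,z$ are pairwise orthogonal,
\[
\prod_{s,s'\in\{\pm1\}}t_{sy_0+s'e_j+z}(ss')=(t_{y_0,e_j})^4.
\]
The left side lies in $\cG$, so $t_{y_0,e_j}\in\cG$.

Let $\mathfrak h$ be the set of $y\in Re_i+Rf_i$ with $t_{y,e_j}\in\cG$. It is stable under $\SL_2(\Z)$. For $y,y'\in\mathfrak h$, direct computation gives
\[
t_{y,e_j}\,t_{y',e_j}=t_{y+y',e_j}\,t_{e_j}(\omega(y,y')).
\]
Multiplying this by the same identity for $-y,-y'$ shows that $t_{e_j}(2\omega(y,y'))\in\cG$. Hence $t_{e_j}(\omega(y,y'))\in\cG$ and $y+y'\in\mathfrak h$. Since $\SL_2(\Z)$ additively generates all $2\times2$ integer matrices, $\mathfrak h=\mathfrak ae_i+\mathfrak af_i$ for an additive subgroup $\mathfrak a\subset R$, which contains $1$ and $x$. The same reasoning with the sites exchanged shows that $\mathfrak h'=\{y\in Re_j+Rf_j:t_{e_i,y}\in\cG\}$ has this form too, with the same $\mathfrak a$ because $t_{e_i,be_j}=t_{be_i,e_j}$.

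For $b,b'\in\mathfrak a$ we have seen that $t_{e_j}(bb')\in\cG$. Conjugating $t_{e_i,f_j}$ by it gives $f_j+bb'e_j\in\mathfrak h'$, so $bb'\in\mathfrak a$. Thus $\mathfrak a$ is a subring containing $x$, that is, $\mathfrak a=R$. It follows that $\cG$ contains all elementary matrices on the sites $i,j$, and Lemma \ref{lem:gauss} finishes the proof.
\end{proof}

Now let $\Omega_W:=R^{2W}\otimes M=(M^2)^W$. The group $\Sp_W$ permutes $\Omega_W$, so it acts unitarily on
\[
\ell^2(\Omega_W)=\bigotimes_{i\in W}\ell^2(M^2)
\]
by $g\one_\cA=\one_{g\cA}$. Let $\Pi_W$ be the average of this action, which is the orthogonal projection onto invariant functions.

\begin{defi}
A \emph{phase} is a pair $\alpha=(M',\chi)$, where $M'\subset M$ is a submodule and $\chi$ is a character of the additive group $\wedge^2M'$. We set
\[
\varphi_\alpha(u,v):=\begin{cases}|M'|^{-1}\chi(u\wedge v)&u,v\in M'\\0&\text{otherwise}\end{cases}\qquad\text{and}\qquad\varphi_\alpha^W:=\bigotimes_{i\in W}\varphi_\alpha.
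\]
The number of phases is $J:=\sum_{M'\subset M}|{\wedge^2}M'|$.
\end{defi}

The $\varphi_\alpha$ are unit vectors in $\ell^2(M^2)$, and no two are proportional. So there is a constant $\rho\in(0,1)$ with
\begin{equation}\label{eq:overlap}
|\langle\varphi_\alpha^W,\varphi_\beta^W\rangle|\le\rho^{|W|}\qquad\text{for }\alpha\ne\beta.
\end{equation}

\begin{prop}\label{prop:phases}
The range of $\Pi_W$ is the span of the vectors $\varphi_\alpha^W$.
\end{prop}

\begin{proof}
Let $\xi=(u,v)\in\Omega_W$ have entries in $M'$, and put $\theta(\xi)=\sum_iu_i\wedge v_i\in\wedge^2M'$. If $m_1,\ldots,m_n$ generate $M'$ and $\xi=\sum_ky_k\otimes m_k$, then
\begin{equation}\label{eq:wronskian}
\theta(\xi)=\sum_{k<l}\omega(y_k,y_l)\,m_k\wedge m_l.
\end{equation}
Hence $\Sp_W$ preserves both $\theta(\xi)$ and the submodule generated by the entries of $\xi$, and each $\varphi_\alpha^W$ is invariant.

We claim that if the entries of $\xi$ and of $\xi'$ both generate $M'$, and $\theta(\xi)=\theta(\xi')$, then $\xi$ and $\xi'$ lie in one orbit. This suffices. Indeed, by the claim and Fourier expansion on $\wedge^2M'$, an invariant function supported on the $\xi$ generating $M'$ agrees there with a combination of the $\varphi^W_{(M',\chi)}$. The difference is invariant and supported on $\xi$ generating smaller submodules, so we may induct on $|M'|$.

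To prove the claim, assume $R$ is local and take $m_1,\ldots,m_n$ to be minimal generators. Write $\xi=\sum y_k\otimes m_k$ and $\xi'=\sum y_k'\otimes m_k$. In any such expression the $y_k$ are linearly independent over the residue field, so $z\mapsto(\omega(z,y_k))_k$ maps $R^{2W}$ onto $R^n$. The same holds for the $y'_k$.

By \eqref{eq:wronskian}, the Gram matrices $(\omega(y_k,y_l))$ and $(\omega(y'_k,y'_l))$ differ by an element of the kernel of $\wedge^2R^n\to\wedge^2M'$. Such an element is a sum of terms $r\wedge r'$ with $r,r'\in R^n$ and $\sum r_km_k=0$. Given one such term, choose $z$ with $\omega(z,y_k)=r'_k$ for all $k$, and replace each $y_k$ by $y_k+r_kz$. This leaves $\xi$ unchanged and adds $r\wedge r'$ to the Gram matrix. We may therefore assume that the two Gram matrices are equal.

It remains to map $(y_k)$ to $(y'_k)$, which is Witt's theorem; we recall the argument. Suppose $y_l=y'_l$ for all $l<k$. If $\omega(y'_k,y_k)$ is a unit, then $t_{y'_k-y_k}(\omega(y'_k,y_k)^{-1})$ fixes these $y_l$ and sends $y_k$ to $y'_k$. If not, choose $z_1,z_2$ orthogonal to these $y_l$ with $\omega(y_k,z_1)=\omega(y'_k,z_2)=1$. Some $z\in\{z_1,z_2,z_1+z_2\}$ pairs to a unit with both $y_k$ and $y'_k$. The first case then moves $y_k$ to $y_k+z$, and $y_k+z$ to $y'_k$.
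\end{proof}

Our last lemma bounds the overlap of a Lagrangian with any product of phases, even when the phase varies from site to site. Let $\one_{u=0}$ be the indicator of $\{(u,v)\in\Omega_W:u=0\}$.

\begin{lemma}\label{lem:lagrangian}
For any $g\in\Sp_W$, $Y\subset W$, $\xi\in\Omega_Y$ and phases $(\alpha_i)_{i\in W\setminus Y}$,
\[
\Big|\Big\langle\one_{\{\xi\}}\otimes\bigotimes_{i\in W\setminus Y}\varphi_{\alpha_i},\ g\one_{u=0}\Big\rangle\Big|\le1.
\]
\end{lemma}

\begin{proof}
We have $g\one_{u=0}=\one_{L\otimes M}$, where $L=g\{u=0\}\subset R^{2W}$. We claim that for any submodules $M_i\subset M$,
\begin{equation}\label{eq:lagcount}
\Big|(L\otimes M)\cap\prod_{i\in W}M_i^2\Big|\le\prod_{i\in W}|M_i|.
\end{equation}
Assume $R$ is local. It is enough to choose one of the two coordinates at each site so that the resulting projection $L\to R^W$ is an isomorphism, since these coordinates then determine an element of $L\otimes M$. This may be checked over the residue field. There, let $L'$ be the image of $L$ under $(u,v)\mapsto u$, and choose $I\subset W$ such that $L'$ projects isomorphically onto the coordinates in $I$. Suppose $(u,v)\in L$ has $u=0$ on $I$ and $v=0$ off $I$. Then $u=0$, so $v$ is orthogonal to $L'$ because $L$ is isotropic. As $v$ is supported on $I$, it vanishes. So the projection to these coordinates is injective, hence bijective, and \eqref{eq:lagcount} follows.

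Now let $M_i$ be the submodule of $\alpha_i$ for $i\notin Y$, and let $M_i=0$ for $i\in Y$. The elements of $L\otimes M$ which contribute to the inner product, if there are any, form a coset of the group in \eqref{eq:lagcount}. Each contributes a term of modulus $\prod_i|M_i|^{-1}$.
\end{proof}

\section{Relaxation of the transfer dynamics}\label{sec:relax}

In this section $\Gamma$ is a connected graph with $N$ vertices and degrees at most $\Delta$, and $N$ is larger than a constant. The potential on the rows $\Gamma\times\{s\}$ is as in Theorem \ref{thm:main}. We view the transfer matrices \eqref{eq:transfer} as independent random elements of $\Sp_\Gamma$, and define contractions of $\ell^2(\Omega_\Gamma)$ by
\[
T_s:=\E\, g_s.
\]
With $\Pi:=\Pi_\Gamma$, we have $T_s\Pi=\Pi T_s=\Pi$. Our goal is the following.

\begin{thm}\label{thm:relax}
In the above setting:
\begin{enumerate}[label=(\roman*)]
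\item $\|T_3T_2T_1-\Pi\|_{op}\le1-c(\log N)^{-9}$.
\item Let $X_0$ be either the vector $\one_{u=0}$ or the identity operator. For all $s\ge(\log N)^{21}$,
\[
\|T_s\cdots T_1X_0-\Pi X_0\|\le\exp\big(-s/(\log N)^{10}\big).
\]
\end{enumerate}
\end{thm}

Since the laws of the potential are arbitrary apart from being balanced, the theorem applies to any collection of rows taken in any order.

\subsection{Three rows} Let $U$ be the transfer matrix with zero potential, so that $g_s=U\prod_it_{e_i}(V_{i,s})$. We have $Ue_i=-f_i$ and
\[
\te_i:=U^{-1}e_i=f_i+xe_i-\sum_{j\sim i}e_j.
\]
Moving the copies of $U$ to the outside gives
\begin{equation}\label{eq:K}
T_3T_2T_1=U^2KU,\qquad K:=\prod_{i\in\Gamma}P_{\te_i}\prod_{i\in\Gamma}P_{e_i}\prod_{i\in\Gamma}P_{f_i}.
\end{equation}
Here each $P_y$ is a contraction of the form $\E\,t_y(V)$, for a balanced variable $V$ depending on $y$. The factors within each of the three products commute. The operators $P_{e_i},P_{f_i}$ act only at $i$, and $P_{\te_i}$ acts only at $i$ and its neighbors. For $W\subset\Gamma$, let $\overline W$ consist of $W$ and its neighbors, and define an operator on $\ell^2(\Omega_{\overline W})$ by
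\[
K_W:=\prod_{i\in W}P_{\te_i}\prod_{i\in\overline W}P_{e_i}\prod_{i\in\overline W}P_{f_i}.
\]

\begin{lemma}\label{lem:localgap}
If $W$ is connected and $|W|\ge2$, then $K_W^*K_W\le1-c|W|^{-7}(1-\Pi_W)$.
\end{lemma}

\begin{proof}
First consider one factor $P=\E\,t_y(V)$. If $V'$ is an independent copy of $V$, then
\[
\|F\|^2-\|PF\|^2=\tfrac12\,\E\|t_y(V-V')F-F\|^2.
\]
For each prime dividing $a$, the difference $V-V'$ is nonzero modulo that prime with probability at least $\eps$. So the values which it takes with probability at least $\eps/a$ generate $\Z/a\Z$. By the triangle inequality, both $\|t_y(1)F-F\|$ and $\|PF-F\|$ are at most $C(\|F\|^2-\|PF\|^2)^{1/2}$.

Now fix $F$ and put $\zeta^2=\|F\|^2-\|K_WF\|^2$. Apply the $O(|W|)$ factors of $K_W$ to $F$ one at a time. The successive losses of squared norm sum to $\zeta^2$, so by Cauchy-Schwarz every intermediate vector is within $C|W|^{1/2}\zeta$ of $F$. It follows that
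\begin{equation}\label{eq:almostinv}
\|t_y(1)F-F\|\le C|W|^{1/2}\zeta\qquad\text{for all }y\in\{\te_i,e_i,f_i:i\in W\}.
\end{equation}

For adjacent $i,j\in W$, Lemma \ref{lem:generate} writes each element of $\Sp_{\{i,j\}}$ as a word in five of these $t_y(1)$. The word may be taken of bounded length, as the five generate a subgroup of $\Sp_{2(\Delta+1)}(R)$. This applies in particular to the matrix exchanging the sites $i$ and $j$. Since $W$ is connected, any elementary matrix in $\Sp_W$ is conjugate, by at most $|W|$ such exchanges, to one on adjacent sites. By Lemma \ref{lem:gauss}, every $g\in\Sp_W$ is thus a word of length at most $C|W|^3$, and \eqref{eq:almostinv} gives $\|gF-F\|\le C|W|^{7/2}\zeta$. Averaging over $g$ gives $\|(1-\Pi_W)F\|^2\le C|W|^7\zeta^2$, as required.
\end{proof}

\subsection{Blocks and defects} The projections $\Pi_W$ for overlapping sets $W$ need not commute. We now approximate them by projections which do. Set
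\[
w:=\lceil3\log N/\log(1/\rho)\rceil,
\]
so that $\rho^w\le N^{-3}$. Partition $\Gamma$ into connected \emph{blocks} with between $w$ and $(\Delta+1)w$ vertices. To do this, root a spanning tree, repeatedly remove a minimal subtree of descendants with at least $w$ vertices, and join what is left at the end to an adjacent block. There are at least two blocks, as $N$ is large.

Choose a spanning tree of the adjacency graph of the blocks, and call its edges \emph{links}. A link $b=\{B,B'\}$ gives a connected set $W_b=B\cup B'$. There are $O(w)$ blocks within distance $2$ of $W_b$, and each block lies on $O(w)$ links. So we may color the links with $h\le Cw^2$ colors in such a way that the sets $\overline{W_b}$ of each color are disjoint. By Lemma \ref{lem:localgap} there is $\gamma=cw^{-7}\le1/2$ with
\begin{equation}\label{eq:linkgap}
K_{W_b}^*K_{W_b}\le1-\gamma(1-\Pi_{W_b})\qquad\text{for every link }b.
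\end{equation}

For each block $B$, orthonormalize the vectors $\varphi_\alpha^B$ by the inverse square root of their Gram matrix. By \eqref{eq:overlap} this gives orthonormal vectors
\begin{equation}\label{eq:hat}
\hat\varphi_\alpha^B=\varphi_\alpha^B+\sum_\beta O(N^{-3})\,\varphi_\beta^B.
\end{equation}
Label the line through $\hat\varphi_\alpha^B$ by $\alpha$, and label the orthogonal complement of these $J$ lines in $\ell^2(\Omega_B)$ by $*$. Taking tensor products splits $\ell^2(\Omega_\Gamma)$ into orthogonal subspaces indexed by labelings $\sigma=(\sigma_B)_B$. Let $Q_\sigma$ be the corresponding projections.

\begin{defi}
A link $\{B,B'\}$ is a \emph{defect} of $\sigma$ unless $\sigma_B=\sigma_{B'}\ne*$. The operator $\cD$ acts on the range of $Q_\sigma$ as multiplication by the number of defects of $\sigma$. The operator $\cD_r$ is defined in the same way, counting only defects of color $r$.
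\end{defi}

The next two propositions treat functions with many defects and with few. Put $\kappa:=\gamma/(2h)\ge cw^{-9}$.

\begin{prop}\label{prop:high}
We have $\|K-\Pi\|_{op}^2\le1-\kappa$, and for every $k\ge0$,
\[
\|K\one_{\cD>k}\|_{op}\le\sqrt{2h}\,e^{-\kappa k}.
\]
\end{prop}

\begin{proof}
For a link $b=\{B,B'\}$, let $\hat\Pi_b$ be the projection onto the span of the vectors $\hat\varphi_\alpha^B\otimes\hat\varphi_\alpha^{B'}$. Thus $1-\hat\Pi_b$ is the indicator that $b$ is a defect. By Proposition \ref{prop:phases} and \eqref{eq:hat}, $\|\Pi_{W_b}-\hat\Pi_b\|_{op}\le CN^{-3}$. As $\gamma\le1/2$, \eqref{eq:linkgap} gives
\[
K_{W_b}^*K_{W_b}\le(1+CN^{-3})\big(1-\gamma(1-\hat\Pi_b)\big).
\]
Fix a color $r$. By \eqref{eq:K}, $K=K'\bigotimes_bK_{W_b}$, where $b$ runs over the links of color $r$ and $K'$, the product of the remaining factors, is a contraction. Tensor products preserve inequalities between positive operators, and there are at most $N$ links. Hence
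\begin{equation}\label{eq:color}
K^*K\le(1+N^{-1})(1-\gamma)^{\cD_r}\qquad\text{for each color }r.
\end{equation}

Averaging \eqref{eq:color} over $r$ gives $K^*K\le(1+N^{-1})(1-2\kappa\one_{\cD>0})$. The kernel of $\cD$ has dimension $J$, and $N^{-1}\le\kappa$. By the min-max principle, $K^*K$ has at most $J$ eigenvalues larger than $1-\kappa$. The range of $\Pi$ accounts for all of them, since it has dimension $J$ by Proposition \ref{prop:phases} and \eqref{eq:overlap}, and $K\Pi=\Pi K=\Pi$. This proves the first claim.

A labeling with more than $k$ defects has more than $k/h$ defects of some color. So any $F$ in the range of $\one_{\cD>k}$ is an orthogonal sum $\sum_rF_r$, with $F_r$ in the range of $\one_{\cD_r>k/h}$. By \eqref{eq:color}, $\|KF_r\|\le\sqrt2\,e^{-\kappa k}\|F_r\|$. Summing over $r$ and using Cauchy-Schwarz gives the second claim.
\end{proof}

\begin{prop}\label{prop:low}
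Let $X_0$ be as in Theorem \ref{thm:relax}, and let $X$ be a convex combination of the $gX_0$, $g\in\Sp_\Gamma$. There is a constant $C_1$ such that for every integer $k\ge1$,
\[
\|\one_{\cD\le k}X\|\le e^{C_1wk}.
\]
\end{prop}

\begin{proof}
By convexity we may take $X=gX_0$. Let $\sigma$ have at most $k$ defects, and let $Y$ be the union of the blocks labeled $*$. Each of these lies on a defect, so $|Y|\le2k(\Delta+1)w$. We claim that
\begin{equation}\label{eq:onesigma}
\|Q_\sigma X\|^2\le4|M|^{2|Y|}.
\end{equation}
If $X_0$ is the identity then $X$ is unitary, so the left side is the rank of $Q_\sigma$, which is at most $|M|^{2|Y|}$. If $X_0=\one_{u=0}$, then
\[
\|Q_\sigma X\|^2\le\sum_{\xi\in\Omega_Y}\Big|\Big\langle\one_{\{\xi\}}\otimes\bigotimes_{B:\,\sigma_B\ne*}\hat\varphi^B_{\sigma_B},\ g\one_{u=0}\Big\rangle\Big|^2.
\]
Expand each $\hat\varphi$ by \eqref{eq:hat}. The absolute values of the coefficients in the resulting sum add up to at most $(1+CN^{-3})^N\le2$, so each inner product has modulus at most $2$ by Lemma \ref{lem:lagrangian}. This proves \eqref{eq:onesigma}.

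Removing the defects cuts the tree of blocks into at most $k+1$ pieces, and $\sigma$ is constant on each. So at most $(N+1)^k(J+1)^{k+1}$ labelings have at most $k$ defects. Summing \eqref{eq:onesigma} over them and using $\log N\le Cw$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
Part (i) follows from \eqref{eq:K} and Proposition \ref{prop:high}, since $U$ is unitary and $U\Pi=\Pi U=\Pi$.

For (ii), let $X_j=T_{3j}\cdots T_1X_0$ and $y_j=\log\|X_j\|$. The sequence $y_j$ is nonincreasing, and $y_0\le N\log|M|$. Each $UX_j$ is a convex combination of the $gX_0$. Splitting it according to whether $\cD\le k$, and applying \eqref{eq:K} and Propositions \ref{prop:high} and \ref{prop:low} to the next three rows, we get
\[
\|X_{j+1}\|\le e^{C_1wk}+\sqrt{2h}\,e^{-\kappa k}\|X_j\|\qquad\text{for all }k\ge1.
\]
If $y_j\ge w^{11}$, take $k=\lfloor y_j/(2C_1w)\rfloor$. The first term is then at most $e^{y_j/2}$. Moreover $\kappa k\ge cy_jw^{-10}\ge cw$, which is much larger than $\log h$. Therefore
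\[
y_{j+1}\le(1-cw^{-10})\,y_j\qquad\text{whenever }y_j\ge w^{11}.
\]
It follows that $y_{j_0}\le w^{11}$ for some $j_0\le Cw^{10}\log N\le Cw^{11}$. Using (i) for the remaining rows,
\[
\|T_s\cdots T_1X_0-\Pi X_0\|\le\exp\big(w^{11}-cw^{-9}(\lfloor s/3\rfloor-j_0)\big).
\]
Since $w$ has the order of $\log N$, this is at most $\exp(-s/(\log N)^{10})$ when $s\ge(\log N)^{21}$ and $N$ is large.
\end{proof}

\section{Cokernels, eigenvalues and eigenvectors}\label{sec:moments}

We now use the setting of Theorem \ref{thm:main}, and drop the subscript $n$. Because $H$ is symmetric, $\Hom_R(\cok_R(H-x),M)$ is the set of \emph{solutions} $\psi\in M^\La$ of $H\psi=x\psi$. The surjections are the solutions whose entries generate $M$.

\begin{prop}\label{prop:count}
The expected number of solutions is
\[
J+O\big(\rho^N+e^{-m/(\log N)^{10}}\big).
\]
Furthermore, uniformly in $\cA\subset\Omega_\Gamma$ and in $s$ with $\min(s,m-s)\ge(\log N)^{21}$, the expected number of solutions with $(\psi_s,\psi_{s+1})\in\cA$ is at most
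\[
J\sum_\alpha\|\one_\cA\varphi_\alpha^\Gamma\|^2+o(1).
\]
\end{prop}

\begin{proof}
Suppose first that the rows form a path. A solution is a trajectory of $g_1,\ldots,g_m$ which starts in $\{u=0\}$ and ends in $\{v=0\}$. The expected number with $(\psi_s,\psi_{s+1})\in\cA$ is therefore
\begin{equation}\label{eq:path}
\big\langle T_{s+1}^*\cdots T_m^*\one_{v=0},\ \one_\cA\,T_s\cdots T_1\one_{u=0}\big\rangle.
\end{equation}
Both $\one_{u=0}$ and $\one_{v=0}$ have inner product $1$ with every $\varphi_\alpha^\Gamma$. So they have the same image $\Phi$ under $\Pi$, and $\|\Phi-\sum_\alpha\varphi_\alpha^\Gamma\|=O(\rho^N)$ by \eqref{eq:overlap}. The involution $S(u,v)=(v,u)$ permutes the $\varphi^\Gamma_\alpha$, so it commutes with $\Pi$ and fixes $\Phi$. Also $g_s^{-1}=Sg_sS$ by \eqref{eq:transfer}, so the first vector in \eqref{eq:path} equals $ST_{s+1}\cdots T_m\one_{u=0}$.

Theorem \ref{thm:relax} now shows that this vector and $T_s\cdots T_1\one_{u=0}$ each differ from $\Phi$ by a vector orthogonal to $\Phi$, with norms at most $e^{-(m-s)/(\log N)^{10}}$ and $e^{-s/(\log N)^{10}}$ respectively. Taking $\cA=\Omega_\Gamma$ and $s=\lfloor m/2\rfloor$ gives the first claim. In general \eqref{eq:path} equals $\|\one_\cA\Phi\|^2+o(1)$, which gives the second by Cauchy-Schwarz.

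If the rows form a cycle, solutions are periodic trajectories, and \eqref{eq:path} is replaced by
\[
\Tr(\one_\cA\,T_s\cdots T_1T_m\cdots T_{s+1}).
\]
Cut the product of the $T$'s into two halves $X$ and $X'$, so that $XX'=\Pi+(X-\Pi)(X'-\Pi)$. By Theorem \ref{thm:relax} with $X_0$ the identity, the trace is within $e^{-m/(\log N)^{10}}$ of
\[
\Tr(\one_\cA\Pi)=\sum_\alpha\|\one_\cA\varphi_\alpha^\Gamma\|^2+O(\rho^N).
\]
Both claims follow.
\end{proof}

We next check that dense symmetric matrices have the moments \eqref{eq:moments}. Without the variable $x$, this computation appears in \cite{CKLPW}.

\begin{lemma}\label{lem:dense}
If $H$ is a uniformly random symmetric $n\times n$ matrix over $\Z/a\Z$, then $\E\,\#\Sur_R(\cok_R(H-x),M)\to|{\wedge^2_R}M|$ as $n\to\infty$.
\end{lemma}

\begin{proof}
If $H\psi=x\psi$, the subgroup generated by the entries of $\psi$ is stable under $x$. So only those $\psi\in M^n$ which generate $M$ as a group contribute. For such $\psi$, the vector $H\psi$ is uniform on
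\[
\Big\{\psi'\in M^n:\sum_i\psi_i\wedge\psi'_i=0\text{ in }\wedge^2_\Z M\Big\},
\]
a subgroup of index $|{\wedge^2_\Z}M|$. To see this, work one prime at a time and change basis so that $\psi=(m_1,\ldots,m_r,0,\ldots,0)$ with $M=\bigoplus\Z m_i$. The only constraints on $H\psi$ are then that the coefficient of $m_j$ in its $i$th entry equals that of $m_i$ in its $j$th, modulo the smaller of their orders.

The expectation is therefore $|{\wedge^2_\Z}M|\Pr(\sum_i\psi_i\wedge x\psi_i=0)+o(1)$, with $\psi$ uniform in $M^n$. This sum is a random walk whose steps may be zero, so it equidistributes on the subgroup $D$ generated by the elements $u\wedge xu$, $u\in M$. As $|M|$ is odd, polarization shows that $D$ is also generated by the elements $xu\wedge v-u\wedge xv$. Hence $(\wedge^2_\Z M)/D=\wedge^2_RM$.
\end{proof}

The passage from moments to distributions uses the inversion method of Sawin-Wood \cite{SW}. We include the argument, since its convergence must be checked for these moments.

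\begin{lemma}\label{lem:momentproblem}
Suppose that random finite $R$-modules $X_n$ satisfy $\E\,\#\Sur_R(X_n,M)\to|{\wedge^2}M|$ for all finite $M$. Then $X_n$ converges in distribution, and the limit is the unique law satisfying \eqref{eq:moments}.
\end{lemma}

\begin{proof}
The moments for simple $M$ show that the number of generators of $X_n$ is tight, so $X_n$ is tight. The identity $\#\Hom(X_n,M)^2=\#\Hom(X_n,M\oplus M)$ gives uniform integrability, so each subsequential limit $X$ satisfies \eqref{eq:moments}. It remains to show that \eqref{eq:moments} determines $\Pr(X\cong F)$ for each finite module $F$.

For a semisimple module $E=\bigoplus_jk_j^{e_j}$, where the $k_j$ are the residue fields of $R$, let $\mu(E)=\prod_j(-1)^{e_j}|k_j|^{\binom{e_j}2}$. The sum of $\mu(Y/Y')$ over all submodules $Y'$ of a finite module $Y$ with semisimple quotient is $1$ if $Y=0$, and $0$ otherwise. Applying this to the kernel $Y$ of each surjection $X\to F$ gives
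\begin{equation}\label{eq:inversion}
|\Aut F|\,\one(X\cong F)=\sum_E\frac{\mu(E)}{|\Aut E|\,|\Hom(F,E)|}\sum_{\vartheta\in\Ext^1(F,E)}\#\Sur(X,G_\vartheta),
\end{equation}
where $G_\vartheta$ is the extension with class $\vartheta$. Here $|\Aut E|$ counts the identifications $Y/Y'\cong E$, and $|\Hom(F,E)|$ counts the automorphisms of an extension. It suffices to show that the expectation of the right side converges absolutely.

That sum factors over the local factors of $R$, so let $R$ be local with residue field $k$ of size $q$. Put $E=k^e$ and $r=\dim_k(F\otimes k)$, and let $C$ depend on $R$ and $F$. A class $\vartheta$ is an $e$-tuple in $\Ext^1(F,k)$. The span of the tuple has dimension $j\le C$, and at most $Cq^{je}$ tuples give each $j$. For these, $G_\vartheta\cong G'\oplus k^{e-j}$, where $G'$ is an extension of $F$ by $k^j$ for which $\Hom(k^j,k)\to\Ext^1(F,k)$ is injective. Thus $\dim_k(G'\otimes k)=r$, and
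\[
|{\wedge^2}G_\vartheta|=|{\wedge^2}G'|\,q^{r(e-j)+\binom{e-j}2}\le Cq^{re+\binom e2-je}.
\]
Since $|\Hom(F,E)|=q^{re}$, the terms with $E=k^e$ contribute at most $Cq^{2\binom e2}/|\GL_e(k)|\le Cq^{-e}$ in absolute value. This is summable in $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:count}, for every $M$,
\[
\sum_{M'\subset M}\E\,\#\Sur_R(\cok_R(H-x),M')\longrightarrow\sum_{M'\subset M}|{\wedge^2}M'|.
\]
Induction on $|M|$ gives
\begin{equation}\label{eq:surlimit}
\E\,\#\Sur_R(\cok_R(H-x),M)\longrightarrow|{\wedge^2}M|.
\end{equation}
Now apply Lemmas \ref{lem:dense} and \ref{lem:momentproblem}.
\end{proof}

A box is the product of its longest side, with $m=L_1$ vertices, and a cross-section with $N=L_2\cdots L_d\le m^{d-1}$ vertices. So the above results apply to boxes as soon as $L_2\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:cok}]
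Choose $k$ with $p^{k-1}G=0$. Then $\cok(H)\cong G$ if and only if $\cok(H)\otimes\Z/p^k\Z\cong G$. By Theorem \ref{thm:main} with $R=\Z[x]/(p^k,x)$, this event has the same limiting probability as for Haar symmetric matrices, which is \eqref{eq:sym}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Let $H$ be either $H_n$ or a Haar symmetric matrix. Let $X$ be the cokernel of $H-x$ over $\Z_p[x]$; this is the free $\Z_p$-module on which $H$ acts, with $x$ acting as $H$. By Hensel's lemma $X=X_f\oplus X'$, where $f$ acts nilpotently on $X_f/pX_f$ and invertibly on $X'$. The characteristic polynomial of $x$ on $X_f$ is $P_f(H)$.

Fix $\ell\ge1$. If $f^\ell X_f\not\subset pX_f$, then $X$ surjects onto $M=\F_p[x]/(\pi^\ell)$ for some irreducible factor $\pi$ of $f\bmod p$, and it does so in at least $|\Aut M|\ge p^{\ell-1}$ ways. Since $\wedge^2M=0$, \eqref{eq:surlimit} and Lemma \ref{lem:dense} bound the probability of this event by $p^{1-\ell}\deg f+o(1)$.

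Off this event, $X\otimes_{\Z_p[x]} R=X_f/p^kX_f$ for the finite ring $R=\Z_p[x]/(p^k,f^{k\ell})$. So $P_f(H)\bmod p^k$ agrees there with a fixed function of $\cok_R(H-x)$. By Theorem \ref{thm:main}, the law of this module converges in total variation, with the same limit for both ensembles. Letting $\ell\to\infty$ shows that the laws of $P_f(H)\bmod p^k$ are Cauchy in total variation and have a common limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
There are finitely many values of $\la\bmod p^k$, so fix one. Take $R=M=\Z/p^k\Z$, with $x$ acting as $\la$. Let $\cA$ be the set of $(u,v)\in\Omega_\Gamma$ whose entries generate $M$, and for which some residue occurs in $u$ with frequency further than $\delta/2$ from $p^{-k}$. If a phase has $M'\ne M$, then $\varphi_\alpha^\Gamma$ vanishes on $\cA$. For the one remaining phase, $\|\one_\cA\varphi_\alpha^\Gamma\|^2$ is the uniform measure of $\cA$, which tends to $0$ by the law of large numbers.

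Call a row $s$ \emph{bad} for a solution $\psi$ if $(\psi_s,\psi_{s+1})\in\cA$ or $\min(s,m-s)<(\log N)^{21}$. By Proposition \ref{prop:count}, the sum over all solutions of the fraction of bad rows has expectation $o(1)$. So with probability tending to $1$, every solution has at most $\delta m/2$ bad rows. Finally, if $\psi\not\equiv0\bmod p$ then each pair $(\psi_s,\psi_{s+1})$ generates $M$, because the transfer matrices are invertible. On every row which is not bad, the frequencies of such a $\psi$ are therefore within $\delta/2$ of $p^{-k}$.
\end{proof}

\section{Impurities and $p$-adic Dyson Brownian motion}\label{sec:dbm}

We first find the effect of one impurity. The following lemma is a symplectic version of the one-step computation in \cite[Section 4]{VP}. For $g\in\Sp_{2N}(\Q_p)$, write $\la(g)$ for the partition formed by its $N$ largest singular numbers.

\begin{lemma}\label{lem:onestep}
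Fix $g\in\Sp_{2N}(\Q_p)$, and let $y\in\Z_p^{2N}$ be random with $y\bmod p$ uniform on $\F_p^{2N}\setminus\{0\}$. There is a random index $j$, with $\Pr(j=l)=(p-1)p^{-l}/(1-p^{-2N})$ for $1\le l\le2N$, such that the following holds with probability $1-O(p^{-N})$: the partition $\la(t_y(p^{-1})g)$ is obtained from $\la(g)$ by increasing the $j$th part by $1$ and sorting.
\end{lemma}

\begin{proof}
Let $\cL_0=\Z_p^{2N}$, $\cL=g\cL_0$ and $\cL_1=t_y(-p^{-1})\cL_0$. Then $\la(g)$ is the type of the finite abelian group $(\cL_0+\cL)/\cL$, and $\la(t_y(p^{-1})g)$ is the type of $(\cL_1+\cL)/\cL$. Let $\nu_1\ge\dots\ge\nu_{2N}$ be the singular numbers of $g$, so $\nu_N\ge0\ge\nu_{N+1}$. Choose a basis $b_1,\ldots,b_{2N}$ of $\cL_0$ such that the $p^{\nu_l}b_l$ form a basis of $\cL$. Write $y=\sum y_lb_l$, and let $j$ be the first index for which $y_j$ is a unit. It has the stated law.

With probability $1-O(p^{-N})$ we have $j\le N$, and $\omega(y,b_l)$ is a unit for some $l>N$. Assume both. This $b_l$ lies in $\cL\cap\cL_0$, so $\cL_1+\cL$ contains $b_l-t_y(-p^{-1})b_l$, a unit multiple of $p^{-1}y$. Hence
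\[
\cL_1+\cL=(\cL_0+\Z_p\,p^{-1}y)+\cL.
\]
Put $y'=\sum_{l\ge j}y_lb_l$, which is congruent to $y$ modulo $p\cL_0$. Since $\nu_l\le\nu_j$ for $l\ge j$, we may replace $b_j$ by $y'$ in both of the bases above. Then $\cL_0+\Z_p\,p^{-1}y$ is obtained from $\cL_0$ by dividing this one basis vector by $p$. As $\nu_j\ge0$, the effect on the type is to replace $\nu_j$ by $\nu_j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dbm}]
The partition $\la(s)$ changes only at rows with an impurity, and the positions of these rows, multiplied by $\eta$, converge to a Poisson process of rate $1$. The process $\Pois^{(\infty)}((p-1)\tau)$ also jumps at rate $1$, and at each jump it selects the index $j$ with probability $(p-1)p^{-j}$. Fix $k$, and condition on the positions of the impurities. By the hypothesis on $\eta$, with probability tending to $1$ each of the first $k$ impurities is directly preceded by at least $N(\log N)^{10}$ rows without one. It suffices to show that on this event each of these $k$ steps, given the past, is within $o(1)$ in total variation of a step of $\Pois^{(\infty)}$.

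Consider one such impurity, at site $i$ of row $s$. Let $s'$ be the previous row with an impurity, or $0$ if there is none, and condition also on $g=g_{s'}\cdots g_1$. Put $g'=g_{s-1}\cdots g_{s'+1}\in\Sp_{2N}(\Z_p)$. Since $g_s\in\Sp_{2N}(\Z_p)\,t_{e_i}(p^{-1})$, we have
\[
\la(s)=\la\big(t_y(p^{-1})g\big),\qquad y:=(g')^{-1}e_i.
\]
Now take $R=M=\F_p$ with $x=0$. The probability mass function of $y\bmod p$ is $(T_{s-1}\cdots T_{s'+1})^*\one_{\{e_i\}}$, while $\Pi\one_{\{e_i\}}$ is that of the uniform law on $\F_p^{2N}\setminus\{0\}$. By Cauchy-Schwarz and Theorem \ref{thm:relax}(i), the total variation distance between the two is at most
\[
p^N\big(1-c(\log N)^{-9}\big)^{\lfloor(s-s'-1)/3\rfloor}=o(1).
\]
Lemma \ref{lem:onestep} completes the proof.
\end{proof}

\end{document}
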